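\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{times}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bits}{\{0,1\}}
\newcommand{\restated}[2]{\medskip\noindent\textbf{#1 (restated).} {\itshape #2}\medskip}

\begin{document}
\title{Faster Provers for Arbitrary Boolean Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct an interactive oracle proof for the satisfiability of an \emph{arbitrary} Boolean circuit of size $N$. For any $\lambda\geq\log N$, its soundness error is $2^{-\lambda}$ and its prover is a Boolean circuit of size $N\cdot\polylog\,\lambda$. After the circuit has been preprocessed, the verifier makes $\poly(\lambda)$ queries. In particular, negligible soundness error costs the prover a factor of $\poly(\log\log N)$. Holmgren and Rothblum (CRYPTO'22) obtained this overhead for circuits with repeated substructure. For general circuits, the best overhead known was the smaller of $O(\lambda)$ and $\polylog\,N$. Our result is unconditional. With a suitable hash function, it gives succinct arguments of the same overhead.

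The difficulty is the wiring of the circuit, which takes $\Theta(N\log N)$ bits to describe. We treat the wiring constraints as a turnstile stream whose vector should be zero, and test it with a dense linear sketch. As in the streaming algorithm of Alman and Yu (SODA'20), the updates are applied in a batch, at a cost far below the column sparsity of the sketch.
\end{abstract}

\section{Introduction}

In an interactive oracle proof (IOP)~\cite{BCS16,RRR16}, a prover wants to convince a verifier that $C(x,y)=1$ for some $y$, where $C$ is a Boolean circuit of size $N$. The prover sends long messages, and the verifier reads only a few of their bits. IOPs underlie many succinct argument systems, and the cost of the prover is usually the bottleneck. Following~\cite{IKOS08,RR22}, we measure this cost by the size of a Boolean circuit that implements the prover. The ratio of this size to $N$ is the \emph{overhead}.

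For constant soundness error, Ron-Zewi and Rothblum~\cite{RR22} achieved constant overhead. Applications need a negligible error $2^{-\lambda}$, so that $\lambda=\omega(\log N)$, and reaching it by repetition gives overhead $O(\lambda)$. Quasi-linear PCPs~\cite{BS08,BCGT13} have overhead $\polylog\,N$ for every $\lambda$. There are also provers that use $O(N)$ operations over a field of size at least polynomial in $N$~\cite{BCGGHJ17,BCG20,BCL22}, but on Boolean circuits their overhead is again $\Omega(\log N)$.

Holmgren and Rothblum~\cite{HR22} showed that overhead $\polylog\,\lambda$ is possible for a class of circuits with repeated substructure, such as many copies of one small circuit. This left open the case of arbitrary circuits, where a new difficulty appears. The prover must show that the two ends of each wire carry the same bit. The usual methods either send the bits through a routing network with $\Theta(\log N)$ layers, or attach a $\Theta(\log N)$-bit name to each bit and compare two multisets. Both lose a factor of $\log N$ before any error reduction takes place.

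\subsection{Our results}

We remove the restriction on the circuit. The verifier cannot afford to read $C$, so, as is standard, it has oracle access to an \emph{index} that is computed once from $C$. We write $n=|x|$.

\newcommand{\thmmain}{
For every Boolean circuit $C(x,y)$ of size $N$ and every $\lambda\geq\log N$, the language $\{x:\exists y\ C(x,y)=1\}$ has a public-coin IOP with preprocessing, with three prover messages, in which
\begin{itemize}
\item completeness is perfect and the soundness error is at most $2^{-\lambda}$,
\item the prover is a Boolean circuit of size $N\cdot\polylog\,\lambda$, and
\item the verifier makes $\poly(\lambda)$ queries and runs in time $n\cdot\polylog\,\lambda+\poly(\lambda)$.
\end{itemize}}
\begin{theorem}\label{thm_main}
\thmmain
\end{theorem}

For $\lambda=\polylog\,N$ the overhead is $\poly(\log\log N)$. To the best of our knowledge, no overhead of $o(\log N)$ was known for arbitrary circuits, even for soundness error $1/N$. When $\lambda=N^{\Omega(1)}$, the theorem gives nothing beyond quasi-linear PCPs. We do not achieve constant overhead with negligible error.

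One ingredient is not explicit. It is a table of hash values that depends only on $N$ and $\lambda$, and a random table works with probability at least $1-N^{-3}$. Given the table, the index and the prover's circuit are computed from $C$ in polynomial time. For $\lambda=\log N\cdot\poly(\log\log N)$, the table can be sampled during preprocessing with failure probability $2^{-\lambda}$ (Remark~\ref{rem_uniform}).

Kilian's transformation~\cite{Kil92} turns Theorem~\ref{thm_main} into a succinct argument. Call a family of hash functions $\bits^{2\kappa}\to\bits^\kappa$ \emph{suitable} if its members have circuits of size $\kappa\cdot\polylog\,\kappa$ and, for some constant $\eps>0$, circuits of size $2^{\kappa^\eps}$ find a collision in a random member with probability at most $2^{-\kappa^\eps}$. Candidates come from ideal lattices~\cite{LM06,PR06} and from codes~\cite{AHIKV17}.

\newcommand{\thmarg}{
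If a suitable hash family exists, then the language of Theorem~\ref{thm_main} has a constant-round public-coin argument with preprocessing, in which
\begin{itemize}
\item a prover of size $2^\lambda$ makes the verifier accept a given false $x$ with probability at most $2^{-\lambda}$,
\item the honest prover has size $N\cdot\polylog\,\lambda+\poly(\lambda)$, and
\item the communication and the verifier's key have $\poly(\lambda)$ bits, and the verifier runs in time $n\cdot\polylog\,\lambda+\poly(\lambda)$.
\end{itemize}}
\begin{theorem}\label{thm_arg}
\thmarg
\end{theorem}

\subsection{Our technique}

Alman and Yu~\cite{AY20} faced a similar cost of error reduction in turnstile streams. A reliable linear sketch has many nonzero entries per column, so applying one update is slow. They buffer the updates and apply them together as one matrix product, in which $\Theta(\log n)$ bits are handled per operation. We use this idea for the wiring test.

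\paragraph{Wiring as a stream.}
Write the values at all wire ends as a matrix with $B$ rows of $k=\poly(\lambda)$ bits. As in Ligero~\cite{AHIV17}, the prover encodes row $b$ as a polynomial $X_b$ over a field of size $q=\poly(\lambda)$, and the verifier reads $O(\lambda)$ columns of the encoded matrix. This is a small fraction of the proof, and proof composition later reduces it to $\poly(\lambda)$ bits. The gates can be aligned so that they are easy to check.

Now regard each wire end as an update that adds its bit to the coordinate of its wire. The wiring is correct exactly when the resulting vector $\nu$ over $\F_2$ is zero. If $\nu$ has more than $t=\poly(\lambda)$ nonzero entries, we find one by inspecting a $1/\poly(\lambda)$ fraction of the wires. The hard case is a sparse $\nu$.

\paragraph{A sketch that can be checked column by column.}
We hash each wire to a short label, and take the sums of all monomials of degree at most $d=\log t$ in the label bits, weighted by $\nu$. With $O(\log\lambda)$ well-chosen hash functions, this sketch is nonzero on every nonzero $t$-sparse vector. We encode the labels in the same way as the rows. The sketch of column $\beta$, computed from the encoded bits and the encoded labels, is then a polynomial in $\beta$ of degree below $(d+1)k$. So a code of rate $\Theta(1/\log\lambda)$ is enough to verify it.

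\paragraph{Applying the updates in a batch.}
Each column receives $B$ updates, and one update may change far more than $\lambda$ counters. However, the encoded labels depend only on $C$, and they are short enough to take only $O(N^{1/4})$ values. The prover keeps one buffer for each value. Each update is wired directly to its buffer, so it costs one field addition, and its $\Theta(\log N)$-bit address costs no gates. The dense part of the sketch is applied once, to the buffers. Thus the product is computed by the mailman algorithm~\cite{LZ09}, where \cite{AY20} used fast matrix multiplication.

Finally, the prover must look up parts of the index, which has $\Omega(N\log N)$ bits. Here we save a factor of $\log N$ by the method of Lupanov~\cite{Lup56}, also known as the Four Russians method.

Several other ideas are borrowed. Treating sparse and dense vectors separately is familiar from small-bias spaces~\cite{NN93,MST06}. Computing a low-degree function on encoded data, one column at a time, is the principle of packed secret sharing~\cite{FY92}. Our composition step follows~\cite{BGHSV05,RR20}.

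\subsection{Organization}
Section~\ref{sec_prelim} fixes the model and lists the known results we use. Section~\ref{sec_red} shows that the verifier may be allowed to read whole blocks. Section~\ref{sec_main} gives the protocol and proves both theorems. Section~\ref{sec_batch} contains the batch algorithms.

\section{Preliminaries}\label{sec_prelim}

\subsection{Notation}
Logarithms are in base two, and $[m]=\{0,\ldots,m-1\}$. The notation $\tO$ hides $\polylog\,\lambda$ factors only. \emph{Quasi-linear} in $T$ means $T\cdot\polylog\,T$. For a vector $v$ of length $a$ and $I\subseteq[a]$, we write $v^I=\prod_{i\in I}v_i$. Distances between strings are relative Hamming distances.

\subsection{Model of Computation}

Circuits have fan-in two, and their size counts gates, inputs and outputs. The honest prover is one circuit, which may depend on $C$ and $\lambda$. Each of its messages is a function of $x$, $y$ and the verifier's earlier messages. The verifier is a RAM that receives $x$, $N$ and $\lambda$. It sends only random strings, and has oracle access to the index and to the prover's messages. The index is computed honestly. Soundness of an IOP holds against all provers.

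By a \emph{machine} we mean a deterministic multitape Turing machine. A machine can sort in quasi-linear time, and hence can answer a batch of table lookups in time quasi-linear in the size of the table plus that of the requests and answers. A machine running in time $T$ has circuits of size $O(T\log T)$~\cite{PF79}.

All our fields have characteristic two. A representation of $\F_{2^m}$ can be found in time $\poly(m)$~\cite{Sho90}. For polynomials of degree $O(q)$ over $\F_q$, multiplication, division, interpolation and multipoint evaluation cost $q\cdot\polylog\,q$, both on a machine and as circuits~\cite{GG13}.

\subsection{Known Tools}

\begin{proposition}[\cite{Spi96,Jus72}]\label{prop_codes}
There is a constant $\delta_0>0$ such that, for every message length $M$, there are binary codes $E$ and $E'$ of distance at least $\delta_0$ with the following properties. The code $E$ has an encoding circuit of size $O(M)$, which can be constructed in time $\poly(M)$. The code $E'$ is systematic, and a machine can encode it in quasi-linear time.
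\end{proposition}

By padding, we assume that all codeword lengths are powers of two.

\begin{proposition}[multiselection~\cite{HR24}]\label{prop_select}
There is a circuit of size $O(L+m\log^3L)$ that maps $u\in\bits^L$ and $i_1,\ldots,i_m\in[L]$ to $(u_{i_1},\ldots,u_{i_m})$.
\end{proposition}

\begin{proposition}[PCPs of proximity~\cite{BS08,BGHSV05,BCGT13}]\label{prop_pcpp}
Fix $\delta>0$ and a machine that runs on inputs $(\zeta,u)$ within time $T\geq|\zeta|+|u|$. There is a verifier that is given $\zeta$, $|u|$ and $T$, has oracle access to $u$ and to a proof, and runs in time $\poly(|\zeta|,\log T)$, such that:
\begin{itemize}
\item If the machine accepts $(\zeta,u)$, then some proof is always accepted. This proof is computed from $(\zeta,u)$ by a circuit of size $T\cdot\polylog\,T$.
\item If $u$ is $\delta$-far from every $u'$ for which $(\zeta,u')$ is accepted, then every proof is rejected with probability at least $1/2$.
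\end{itemize}
\end{proposition}

The bound on the prover is that of~\cite{BCGT13}, whose prover has quasi-linear work and polylogarithmic depth given the computation history.

\begin{proposition}[{\cite[Lemma~2.3]{BR94}}]\label{prop_tail}
Let $\ell\geq4$ be even, and let $Z$ be a sum of $\ell$-wise independent variables in $[0,1]$, with mean $\mu$. Then $\Pr[|Z-\mu|\geq A]\leq8\big((\ell\mu+\ell^2)/A^2\big)^{\ell/2}$ for all $A>0$.
\end{proposition}

\section{Reduction to Block Protocols}\label{sec_red}

In a \emph{block protocol}, the index is a list of strings, which we call blocks. The interaction has the following form, in which all lengths are determined by the numerical parameters.
\begin{enumerate}
\item The prover sends a list of blocks of a common length $M$.
\item The verifier sends coins, and the prover answers with a single block, the \emph{response}.
\item The verifier sends more coins. These select $r\geq1$ blocks from the index and the first message.
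\item The verifier computes a string $v$ from $x$ and the coins. It decides by running a fixed machine $\cM$ on $\zeta$, $v$, the response and the selected blocks. Here $\zeta$ consists of the parameters and the coins.
\end{enumerate}
The \emph{decision time} $T$ is an upper bound on the running time of $\cM$, on its input length, and on $M$. The \emph{prover size} $P$ is the size of a circuit that produces the honest messages and, at the end, also outputs $v$ and all the selected blocks, including those from the index.

\begin{proposition}\label{prop_comp}
A block protocol with perfect completeness and soundness error $\eps$ gives an IOP with three prover messages and perfect completeness that has
\begin{itemize}
\item soundness error $\eps+2^{-\lambda-1}$,
\item a prover of size $O(P)+rT\cdot\polylog\,T$, and
\item a verifier that, beyond computing $v$ and $E'(v)$, uses $\poly(r,\lambda,|\zeta|,\log T)$ time and queries.
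\end{itemize}
\end{proposition}

\begin{proof}
Let $\Delta$ describe the encoding circuit of $E$ for length $M$. It has $O(M\log M)$ bits, and we add it to the index as a new block. The blocks of the first message are sent encoded by $E$. The index blocks and the response are encoded by $E'$. The verifier computes $E'(v)$ itself. We refer to $\Delta$, $v$, the response and the selected blocks as the $r+3$ \emph{pieces}.

After step 3, the prover forms a string $m$. It contains all the pieces and, for each selected block of the first message, the values of all wires of the circuit $\Delta$ on that block. We pad these parts to fixed lengths, so that $|m|=O(T\log T)$. The prover sends $E'(m)$.

For each piece $i$, consider the following condition on a pair of strings $(u,u')$:
\begin{enumerate}
\item[(a)] $u'=E'(m)$ for some $m$, and $\cM$ accepts $\zeta$ together with the pieces in $m$;
\item[(b)] the wire values in $m$ are correct for the circuit described in $m$;
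\item[(c)] $u$ is the encoding of the $i$-th piece of $m$. For a block of the first message, this means that $u$ equals the output wires recorded in $m$.
\end{enumerate}
A machine can decide this in time $T\cdot\polylog\,T$, using sorting for (b). We repeat the shorter of $u,u'$ until the two have equal length. For each $i$, the prover sends a PCP of proximity with $\delta=\delta_0/5$ for the oracle of piece $i$ paired with its oracle for $E'(m)$. The verifier checks each of these proofs $\lambda+1$ times. Completeness and the costs follow from Propositions~\ref{prop_codes} and~\ref{prop_pcpp}.

For soundness, turn any IOP prover into a prover for the block protocol by decoding the oracles of its first two messages to nearest codewords. If some pair is $\delta$-far from satisfying its condition, the verifier accepts with probability at most $2^{-\lambda-1}$.

Otherwise, both strings in each pair are within $2\delta<\delta_0/2$ of strings that satisfy the condition. By unique decoding, all $r+3$ conditions then refer to the same $m$. The oracles for $\Delta$, for $v$ and for the index blocks are exact codewords, so these pieces of $m$ are the true ones. By (b), the output wires in $m$ are therefore true encodings under $E$. So the remaining pieces of $m$ are the nearest-codeword decodings of their oracles. By (a), the block verifier accepts these decodings, which happens with probability at most $\eps$ on a false $x$.
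\end{proof}

\section{A Prover-Efficient Protocol}\label{sec_main}

In this section we prove Theorem~\ref{thm_main}.

\restated{Theorem~\ref{thm_main}}{\thmmain}

By Proposition~\ref{prop_comp}, it suffices to give a block protocol with prover size $\tO(N)$ whose decision time is smaller than $N$ by a large power of $\lambda$. We first state the lemmas we need.

The first lemma separates the gates from the wiring. Let $S$ be divisible by $16$, and call the elements of $[S]$ \emph{slots}. Cut a vector $w\in\bits^S$ into equal consecutive sections $w^{(1)},\ldots,w^{(16)}$. We say that $w$ is \emph{locally valid} for $x$ if, coordinatewise over $\F_2$,
\begin{equation}\label{eq_local}
w^{(3)}=1+w^{(1)}w^{(2)},\qquad w^{(4)}=w^{(5)}=w^{(6)},\qquad w^{(7)}=(x,1,0,\ldots,0).
\end{equation}

\begin{lemma}\label{lem_normal}
There is a constant $c_0\geq1$ such that, for every $C$ and every $S\geq c_0N$ divisible by $16$, one can efficiently find a perfect matching $\pi$ of the slots with the following property. There is a locally valid $w$ with $w_p=w_{\pi(p)}$ for all $p$ if and only if $C(x,y)=1$ for some $y$. A circuit of size $O(S)$ computes such a $w$ from $x$ and $y$.
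\end{lemma}

The next two lemmas detect a small and a large number of wiring errors, respectively.

\begin{lemma}\label{lem_sketch}
Let $t=2^d$, $a\geq2d+4$ and $aD\geq12\log S$. There are functions $\varphi_j:[S/2]\to\bits^a$, for $j\in[D]$, with the following property. For every $\nu\in\F_2^{S/2}$ of weight between $1$ and $t$, there are $j\in[D]$ and $I\subseteq[a]$ with $|I|\leq d$ such that
\[
\sum_{e\in[S/2]}\nu_e\,\varphi_j(e)^I=1\quad\text{in }\F_2.
\]
Uniformly random functions have this property with probability at least $1-S^{-3}$.
\end{lemma}

\begin{lemma}\label{lem_sample}
Let $R\leq\sigma$ be powers of two, and cut $[\sigma]$ into intervals of length $R$. Using $O(\lambda\log\sigma)$ coins and time $\sigma\cdot\poly(\lambda,\log\sigma)$, a machine can choose a set $J$ with one element in each interval, such that every fixed $Y\subseteq[\sigma]^2$ of size at least $(16\lambda R)^2$ meets $(J\times[\sigma])\cup([\sigma]\times J)$ except with probability $8\cdot4^{-\lambda}$.
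\end{lemma}

The last three lemmas are the batch algorithms. Let $\F=\F_q$, and let $\K$ be its extension of degree $q$.

\newcommand{\lemmoments}{
Fix $v_0,\ldots,v_{B-1}\in\F^a$. The map from $f\in\F^B$ to the sums $\sum_bf_b\,v_b^I$, for all $I\subseteq[a]$, has a circuit of size $(B+q^{2a})\cdot\polylog\,q$. A machine that is also given the $v_b$ computes it in time $(B+q^{2a})\cdot\poly(a,\log q,\log B)$.}
\begin{lemma}\label{lem_moments}
\lemmoments
\end{lemma}

\newcommand{\lemfinger}{
Given $\gamma\in\K$ and $f\in\F^L$, the sum $\sum_{\ell\in[L]}f_\ell\gamma^\ell$ can be computed at cost $L\cdot\polylog\,q+\poly(q)$, both by a circuit and by a machine.}
\begin{lemma}\label{lem_finger}
\lemfinger
\end{lemma}

\newcommand{\lemtable}{
Fix $m$ strings of length $L\geq2$, where $m\geq\log L$. There is a circuit of size $O(mL/\log L)$ that maps $i\in[m]$ to the $i$-th string.}
\begin{lemma}\label{lem_table}
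\lemtable
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Round $\lambda$ up to a power of two. Let $c\geq3$ be an integer constant that we fix at the end, and let $c'$ be a constant that is sufficiently large in terms of $c$.

Suppose first that $\log N<c'\log^2\lambda$. Let the index be a description of $C$, let the prover send the values of all wires, and let $v=x$. The verifier reads everything and checks it by sorting. This is a block protocol with no error, with $r=2$, and with $P$ and $T$ at most $N\cdot\polylog\,N=\tO(N)$. Proposition~\ref{prop_comp} then proves the theorem. From now on, we assume that
\begin{equation}\label{eq_regime}
\lambda\geq\log N\geq c'\log^2\lambda.
\end{equation}

\medskip\noindent\textbf{Parameters.}
Set
\[
k=\lambda^c,\qquad R=k^2,\qquad t=k(16\lambda R)^2,\qquad d=\log t,\qquad s=8\lambda.
\]
Let $q$ be the least power of two with $q\geq2(d+1)k$. Let $B=\sigma^2$ be the least power of four with $kB\geq c_0N$, and set
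\[
S=kB,\qquad a=\left\lfloor\frac{\log S}{4\log q}\right\rfloor,\qquad D=\left\lceil\frac{12\log S}{a}\right\rceil.
\]
Then $S=O(N)$, $q^a\leq S^{1/4}$ and $aD\leq13\log S$. Each of $d$, $D$, $\log q$ and $q/k$ is $O(\log\lambda)$. In particular,
\begin{equation}\label{eq_size}
qB=\tO(N).
\end{equation}
By~\eqref{eq_regime} and the choice of $c'$, the number $\lambda$ exceeds any constant we need, and $a\geq2d+4$, $R\leq\sigma$, $16\mid B$, $\log q\leq\lambda$ and $\log S\leq2\lambda$. For the same reason, each term of the form $\sqrt S\cdot\poly(q)$ below is at most $B$.

\medskip\noindent\textbf{Encoding and index.}
Take $\pi$ from Lemma~\ref{lem_normal} and the $\varphi_j$ from Lemma~\ref{lem_sketch}. Number the matched pairs by $[S/2]$, and let $e(p)$ be the number of the pair that contains $p$. For $b\in[B]$ and $i\in[k]$, we say that slot $bk+i$ is at position $i$ of row $b$.

Fix distinct $\alpha_0,\ldots,\alpha_{k-1}\in\F$. The \emph{encoding} of a list of $k$ bits is the polynomial of degree less than $k$ that takes these values at $\alpha_0,\ldots,\alpha_{k-1}$. A list of $k$ bit strings is encoded coordinatewise, as a vector of polynomials. For each row $b$, let
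\begin{itemize}
\item $\Pi_b$ be the encoding of the addresses $(\pi(bk+i))_{i\in[k]}$, written with $\log S$ bits each, and
\item $\Lambda_{b,j}$ be the encoding of the labels $(\varphi_j(e(bk+i)))_{i\in[k]}$, for $j\in[D]$.
\end{itemize}
The index has one block for each $\beta\in\F$. It lists $\Pi_b(\beta)\in\F^{\log S}$ and $\Lambda_{b,j}(\beta)\in\F^a$ for all $b$ and $j$.

Any polynomials $X_0,\ldots,X_{B-1}\in\F[z]$ of degree less than $k$ define a vector $w\in\F^S$ by $w_{bk+i}=X_b(\alpha_i)$. Each section consists of $B/16$ whole rows. For $u\in[B/16]$, write $X^{(m)}_u$ for the polynomial of row $u$ in section $m$, and let $U_u$ encode row $u$ of $(x,1,0,\ldots,0)$. Let $Q_0,Q_1,\ldots$ be the list of the polynomials
\[
X_b^2+X_b,\qquad X^{(1)}_uX^{(2)}_u+X^{(3)}_u+1,\qquad X^{(4)}_u+X^{(5)}_u,\qquad X^{(4)}_u+X^{(6)}_u,\qquad X^{(7)}_u+U_u
\]
over all $b$ and $u$. There are at most $2B$ of them. They all vanish at every $\alpha_i$ if and only if $w$ is Boolean and locally valid.

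For $\gamma\in\K$, $j\in[D]$, and $I\subseteq[a]$ with $|I|\leq d$, define
\begin{equation}\label{eq_polys}
h=\sum_b\gamma^bX_b,\qquad g=\sum_\ell\gamma^\ell Q_\ell,\qquad P_{j,I}=\sum_bX_b\,\Lambda_{b,j}^I.
\end{equation}
The degree of $h$ is less than $k$, and the other degrees are at most $(d+1)(k-1)<q/2$. For a pair $e=\{p,\pi(p)\}$, let $\nu_e=w_p+w_{\pi(p)}$. The two slots of a pair have the same labels, so
\begin{equation}\label{eq_sketch}
\sum_{i\in[k]}P_{j,I}(\alpha_i)=\sum_{p\in[S]}w_p\,\varphi_j(e(p))^I=\sum_{e\in[S/2]}\nu_e\,\varphi_j(e)^I.
\end{equation}

\medskip\noindent\textbf{The protocol.}
The block protocol is in Figure~\ref{fig_protocol}. It selects $r=2s$ blocks. Its string $v$ lists $U_u(\beta)$ for the selected $\beta$ and for $u<\lceil(n+1)/k\rceil$; the other $U_u$ are zero. For an honest prover, $w$ is locally valid and $\nu=0$. Hence all checks pass, with (G2) following from~\eqref{eq_sketch}.

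\begin{figure}[ht]
\centering
\fbox{\parbox{0.95\textwidth}{\small
\begin{enumerate}
\item The prover computes $w$ by Lemma~\ref{lem_normal} and encodes its rows as $X_0,\ldots,X_{B-1}$. It sends the matrix $W[b,\beta]=X_b(\beta)$, with one block for each column $\beta\in\F$.
\item The verifier sends a uniform $\gamma\in\K$ and the coins for a set $J$ from Lemma~\ref{lem_sample}. Identify $[B]$ with $[\sigma]^2$. The \emph{sampled rows} are those in $J\times[\sigma]$ followed by those in $[\sigma]\times J$.
\item The prover sends $h\in\K[z]$ of degree less than $k$, and $g\in\K[z]$ and all $P_{j,I}\in\F[z]$ of degree less than $q/2$. For each sampled row $b$, it also sends a \emph{record}. This holds the addresses $p_i=\pi(bk+i)$ for $i\in[k]$, the $k$ bits of row $b$, and, for each $i$, the $k$ bits of the row that contains $p_i$.
\item The field $\F$ is cut into $s$ fixed parts of equal size. The verifier selects one uniform $\beta$ from each part, independently. It reads column $\beta$ of $W$ and block $\beta$ of the index.
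\end{enumerate}
The verifier accepts if the following \emph{global checks} hold:
\begin{itemize}
\item[(G1)] $g(\alpha_i)=0$ for all $i\in[k]$.
\item[(G2)] $\sum_iP_{j,I}(\alpha_i)=0$ for all $j$ and $I$.
\item[(G3)] In the record of each sampled row $b$, the bits given for slots $bk+i$ and $p_i$ are equal for all $i$.
\end{itemize}
and every selected $\beta$ passes the following \emph{column checks}:
\begin{itemize}
\item[(C1)] The equations in~\eqref{eq_polys} hold at $z=\beta$, with each $X_b(\beta)$ replaced by $W[b,\beta]$, also inside the $Q_\ell$.
\item[(C2)] In the record of each sampled row $b$, the encoding of $(p_i)_{i\in[k]}$ has value $\Pi_b(\beta)$ at $\beta$. For each row $b'$ given in the record, the encoding of the given bits has value $W[b',\beta]$ at $\beta$.
\end{itemize}
}}
\caption{The block protocol.}\label{fig_protocol}
\end{figure}

\medskip\noindent\textbf{Soundness.}
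Let $x$ be false, and fix an arbitrary first message $W$. Call a set $A\subseteq\F$ \emph{large} if $|A|\geq3q/4$. Call it \emph{clean} if it is large and every row of $W$ agrees on $A$ with a polynomial of degree less than $k$. Two clean sets share at least $q/2\geq k$ points, so they give the same polynomials. If a clean set exists, call these polynomials $X_b$, and define $w$, $\nu$ and the $Q_\ell$ from them. All of these are determined by $W$, before any coins are sent.

We define three bad events over $\gamma$ and $J$.
\begin{enumerate}
\item \emph{On some large set $A$ that is not clean, the function $\beta\mapsto\sum_b\gamma^bW[b,\beta]$ agrees with a polynomial in $\K[z]$ of degree less than $k$.}

Fix such an $A$. There is a vector $\theta\in\F^A$ that is orthogonal to the evaluations of $1,z,\ldots,z^{k-1}$ on $A$, but not to the restriction of some row of $W$. Agreement on $A$ forces
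\[
\sum_b\gamma^b\sum_{\beta\in A}\theta_\beta W[b,\beta]=0.
\]
The left side is a nonzero polynomial in $\gamma$ of degree less than $B$. By a union bound over $A$, the event has probability at most $2^qB/q^q$.

\item \emph{A clean set exists and some $Q_\ell(\alpha_i)$ is nonzero, but $\sum_\ell\gamma^\ell Q_\ell$ vanishes at every $\alpha_i$.}

Fix one $i$ with a nonzero value. Then $\gamma$ is a root of a fixed nonzero polynomial of degree less than $2B$, which has probability at most $2B/q^q$.

\item \emph{A clean set exists and $\nu$ has more than $t$ nonzero entries, but no sampled row contains a slot $p$ with $w_p\neq w_{\pi(p)}$.}

At least $t/k=(16\lambda R)^2$ rows contain such a slot. By Lemma~\ref{lem_sample}, the event has probability at most $8\cdot4^{-\lambda}$.
\end{enumerate}

Suppose that no bad event occurs and that the response passes the global checks. Let $A$ be the set of all $\beta\in\F$ that would pass the column checks. We claim that $A$ is not large.

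Assume that it is. By (C1) for $h$ and the absence of the first event, $A$ is clean. So $W[b,\beta]=X_b(\beta)$ for all $b$ and all $\beta\in A$. By (C1), the polynomials sent as $g$ and $P_{j,I}$ agree on $A$ with those defined by~\eqref{eq_polys}. Since their degrees are less than $|A|$, they are equal to them. In the same way, (C2) shows that each record contains the true addresses and the true rows of $w$.

By (G1) and the absence of the second event, $w$ is Boolean and locally valid. Since $x$ is false, Lemma~\ref{lem_normal} gives $\nu\neq0$. By (G3) and the absence of the third event, the weight of $\nu$ is at most $t$. Now Lemma~\ref{lem_sketch} and~\eqref{eq_sketch} contradict (G2). This proves the claim.

The densities of $A$ in the $s$ parts of $\F$ therefore have mean less than $3/4$. By the AM--GM inequality, all selected columns lie in $A$ with probability at most $(3/4)^s$. As $q\geq\lambda^3$ and $B\leq4^\lambda$, the soundness error of the block protocol is at most
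\[
(2^q+2)B/q^q+8\cdot4^{-\lambda}+(3/4)^{8\lambda}\leq2^{-\lambda-1}.
\]

\medskip\noindent\textbf{Prover size.}
We bound each task by $\tO(N)$, using~\eqref{eq_size}.
\begin{itemize}
\item \emph{The first message.} Computing $w$ takes $O(S)$ gates. Encoding its $B$ rows takes $\tO(qB)$.

\item \emph{The polynomials $h$ and $g$.} For each $\beta$, we compute all $Q_\ell(\beta)$ from column $\beta$ and $x$, and then apply Lemma~\ref{lem_finger} twice. We then interpolate. The total is $\tO(qB)+\poly(q)$.

\item \emph{The sketch.} For each $\beta$ and $j$, the points $\Lambda_{b,j}(\beta)$ are known at preprocessing time. Lemma~\ref{lem_moments} gives $P_{j,I}(\beta)$ for all $I$ with $\tO(B+\sqrt S)$ gates. Over all $\beta$ and $j$ this is $\tO(qB)$. Interpolating these at most $D2^a$ polynomials costs at most $\sqrt S\cdot\poly(q)$.

\item \emph{The addresses in the records.} Computing $J$ costs at most $\sqrt S\cdot\poly(q)$. Fix one of the two directions and one of the $\sigma/R$ intervals. We must output the addresses for one of $R$ lines of the grid $[\sigma]^2$. The addresses for a line form a fixed string of $L=\sigma k\log S$ bits, and $\log L=\Theta(\log S)$ is less than $R$. By Lemma~\ref{lem_table}, this takes $O(R\sigma k)$ gates. The total is $O(\sigma^2k)=O(S)$.

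\item \emph{The rows in the records.} There are $2B/R$ records, so we need $(k+1)\cdot2B/R\leq4B/k$ rows. We apply Proposition~\ref{prop_select} once for each of the $k$ positions. Since $k\geq\lambda^3$, this takes $k\cdot O(B+(B/k)\log^3B)=O(S)$ gates.

\item \emph{The selected blocks.} The selected columns of $W$, which contain $v$, are obtained with one multiplexer for each part of $\F$. This takes $O(qB\log q)$ gates in total. An index block is a fixed string of $L=O(B\log S\log q)$ bits, and $\log L=\Theta(\log S)$ is less than $q/s$. We apply Lemma~\ref{lem_table} to each part of $\F$, which takes $O(qL/\log L)=O(qB\log q)$ gates in total.
\end{itemize}
Thus $P=\tO(N)$.

\medskip\noindent\textbf{Decision time.}
A record has $k\log S+k(k+1)=O(R)$ bits, so all the records together have $O(B)$ bits. The polynomials in the response can be read, and evaluated on all of $\F$, in time $\sqrt S\cdot\poly(q)$. For each of the $s=8\lambda$ selected columns, the machine does the following.
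\begin{itemize}
\item It checks (C1) by Lemmas~\ref{lem_moments} and~\ref{lem_finger}.
\item It computes the $k$ Lagrange coefficients for $\beta$, and then evaluates the encodings in (C2) with $O(1)$ field operations per bit of the records.
\item It fetches the entries needed for (C2) from the two blocks by sorting.
\end{itemize}
Each step takes time $B\cdot\poly(\log S,\log q)+\sqrt S\cdot\poly(q)$, where the degrees of the polynomials are absolute constants. Since $\log S\leq2\lambda$ and $\log q\leq\lambda$, we get $T\leq B\lambda^{c_1}$ for a constant $c_1$ that does not depend on $c$.

\medskip\noindent\textbf{Composition.}
We now apply Proposition~\ref{prop_comp}. The soundness error becomes at most $2^{-\lambda}$. The additional size of the prover is $rT\cdot\polylog\,T\leq B\lambda^{c_2}$, where again $c_2$ does not depend on $c$. We choose $c\geq c_2$, so that this is at most $Bk=O(N)$.

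The verifier computes $v$ by encoding $\lceil(n+1)/k\rceil$ rows, in time $\tO(n)+\poly(\lambda)$. The string $v$ has $O(\lambda^2(n/k+1))$ bits. So, for $c$ large enough, computing $E'(v)$ takes time $O(n)+\poly(\lambda)$. Finally, $r$, $|\zeta|$ and $\log T$ are all $\poly(\lambda)$. This proves the theorem.
\end{proof}

The next three subsections prove Lemmas~\ref{lem_normal}, \ref{lem_sketch} and~\ref{lem_sample}. The other three lemmas are proved in Section~\ref{sec_batch}.

\subsection{Separating Gates from Wires}

\begin{proof}[Proof of Lemma~\ref{lem_normal}]
Rewrite $C$ with $O(N)$ NAND gates. Then insert $O(N)$ copy gates, each with one input and two outputs, so that every value is used at most once. We count the output of $C$ as a use. Give each NAND gate three aligned slots in sections 1--3, and each copy gate three aligned slots in sections 4--6. The bits of $x$ have their slots in section 7. Call the slots in sections 8--16 \emph{free}, and give a free slot to each bit of $y$ that is used.

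Match the slot that produces each value with the slot that uses it. Match the output of $C$ with the slot that holds the $1$ following $x$. Match every remaining slot of sections 1--7 with a new free slot. There are enough of these, since there are more free slots than other slots. An even number of free slots is left, and we match them arbitrarily.

A locally valid $w$ that is constant on the pairs describes a correct evaluation of $C$ on $x$ and some $y$, with output $1$. Conversely, given such an evaluation, we fill the unused gates with fixed values that satisfy~\eqref{eq_local}, copy each value to its free partner if it has one, and set the other free slots to zero.
\end{proof}

\subsection{Sketching a Few Errors}

\begin{proof}[Proof of Lemma~\ref{lem_sketch}]
Choose the $\varphi_j$ uniformly and independently. We first show that, with the stated probability, every nonempty set of at most $t$ elements has a $j$ for which some label occurs exactly once. This is clear for a single element.

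Fix a set of $u$ elements, where $2\leq u\leq t$, and fix $j$. If no label occurs exactly once, then at least $u/2$ of the elements repeat the label of an earlier element. Since $4u\leq2^{d+2}\leq2^{a/2}$, this has probability at most
\[
2^u(u/2^a)^{u/2}=(4u/2^a)^{u/2}\leq2^{-au/4}.
\]
So the probability that some set fails for all $j$ is at most
\begin{equation}\label{eq_union}
\sum_{u\geq2}(S/2)^u\,2^{-aDu/4}\leq\sum_{u\geq2}(2S^2)^{-u}\leq S^{-3}.
\end{equation}

Now let $\nu$ have weight between $1$ and $t$, and take such a $j$ for its support. Let $Z\subseteq\bits^a$ be the set of labels that occur an odd number of times on the support. Then $1\leq|Z|\leq2^d$.

Starting from $Z$, as long as more than one point remains, choose a coordinate on which the remaining points differ, and keep the smaller side. After at most $d$ steps, one point remains. Hence some product $f$ of at most $d$ factors, each of the form $v_i$ or $1+v_i$, is nonzero at exactly one point of $Z$. Over $\F_2$, this gives
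\[
\sum_e\nu_ef(\varphi_j(e))=\sum_{v\in Z}f(v)=1.
\]
Expand $f$ into monomials. They have degree at most $d$, and one of them must also have sum $1$.
\end{proof}

\begin{remark}\label{rem_uniform}
The functions $\varphi_j$ are the only part of the construction that is not explicit. If we increase $D$ so that $aD\geq12\log S+4\lambda$, then~\eqref{eq_union} is at most $2^{-\lambda}$. This multiplies the cost of the sketch and of the index lookups by $O(\lambda/\log N)$, and the decision time remains $B\lambda^{O(1)}$. So for $\lambda=\log N\cdot\poly(\log\log N)$, randomized preprocessing with no advice gives error $O(2^{-\lambda})$ and overhead $\poly(\log\log N)$.
\end{remark}

\subsection{Sampling Among Many Errors}

\begin{proof}[Proof of Lemma~\ref{lem_sample}]
Let $\ell=2\lambda$. Choose a random polynomial of degree less than $\ell$ over $\F_\sigma$. Evaluate it at a different point for each interval, and use $\log R$ bits of the value as the offset within that interval. The offsets are uniform and $\ell$-wise independent.

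The set $Y$ is contained in the product of its two projections, so one projection $Y'$ has at least $16\lambda R$ elements. It suffices that $J$ meets $Y'$. The size of $J\cap Y'$ is a sum of $\ell$-wise independent indicators, one for each interval, and its mean is $\mu=|Y'|/R\geq8\ell$. By Proposition~\ref{prop_tail} with $A=\mu$, it is zero with probability at most $8(1/8+1/64)^{\ell/2}\leq8\cdot4^{-\lambda}$.
\end{proof}

\subsection{Succinct Arguments}

\restated{Theorem~\ref{thm_arg}}{\thmarg}

We use the following analysis of Kilian's transformation~\cite{CDGS23}. Take a constant-round public-coin IOP with total proof length $L$ and soundness error $\eps_0$. Replace its messages by Merkle commitments, and let the prover open the queried positions at the end. Then a prover of size $\tau$ that proves a false statement with probability $\eps_0+\eta$ gives a collision finder of size $\poly(\tau,L,\kappa,1/\eta)$ that succeeds with probability at least $\eta/2$.

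\begin{proof}
Use Theorem~\ref{thm_main} with $\lambda+2$ in place of $\lambda$, and let $\kappa=\lceil(c_3\lambda)^{1/\eps}\rceil$ for a large constant $c_3$. The index and the prover's messages consist of $\poly(\lambda)$ oracles, and each oracle gets its own Merkle tree. Preprocessing chooses the hash function and gives the verifier the roots of the index oracles.

The verifier queries the index only in the encodings of $\Delta$ and of the selected blocks. The prover of Proposition~\ref{prop_comp} has already computed these encodings, so it needs to rebuild only their trees. It therefore hashes $\tO(N)$ bits in total, with $\tO(N)+\poly(\lambda)$ gates. By Proposition~\ref{prop_select}, it can retrieve the $\poly(\lambda)$ authentication paths within the same bound.

Suppose that a prover of size $2^\lambda$ succeeds on a false $x$ with probability more than $2^{-\lambda}$. A valid opening of a wrong index bit gives a collision, when it is compared with the true tree. If such an opening has probability less than $2^{-\lambda-2}$, then the prover succeeds with probability at least $3\cdot2^{-\lambda-2}$ against a verifier that reads the true index. The result above then applies with $\eta=2^{-\lambda-1}$. In both cases, a circuit of size $2^{O(\lambda)}\poly(\kappa)$ finds a collision with probability at least $2^{-\lambda-2}$. For large $c_3$, this contradicts the assumption.
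\end{proof}

\section{Batched Matrix-Vector Products}\label{sec_batch}

Each of the three remaining lemmas multiplies a vector by a dense matrix, at a cost well below the number of nonzero entries.

\subsection{Moments at Fixed Points}

\restated{Lemma~\ref{lem_moments}}{\lemmoments}

\begin{proof}
For each $v\in\F^a$, form the buffer $F_v=\sum_{b:\,v_b=v}f_b$. The points $v_b$ are fixed, so the circuit wires each $f_b$ into the sum to which it belongs. All the buffers together take at most $B$ additions. Then
\[
\sum_bf_b\,v_b^I=\sum_{v\in\F^a}F_v\,v^I.
\]
Computing the right side for all $I$ takes $O(2^aq^a)\leq O(q^{2a})$ field operations. A machine forms the buffers by sorting the pairs $(v_b,f_b)$, and spends at most $a$ further multiplications on each $v^I$.
\end{proof}

\subsection{Fingerprints in a Large Field}

Buffering combined with fast polynomial arithmetic was also used in streaming by Kane, Nelson, Porat and Woodruff~\cite{KNPW11}.

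\restated{Lemma~\ref{lem_finger}}{\lemfinger}

\begin{proof}
By linear algebra, at cost $\poly(q)$, find a monic $\chi\in\F[z]$ of degree $q$ with $\chi(\gamma)=0$. Pad $f$ with zeros to a length divisible by $q$. We keep a polynomial $\rho$ of degree less than $q$, which is initially zero.

Read $f$ from its highest index down, $q$ entries at a time. View each buffer of $q$ entries as a polynomial $u$ of degree less than $q$, and set
\[
\rho\leftarrow(z^q\rho+u)\bmod\chi.
\]
Each of these $\lceil L/q\rceil$ steps is one division, and costs $q\cdot\polylog\,q$. At the end, $\rho\equiv\sum_\ell f_\ell z^\ell\pmod\chi$. We output $\rho(\gamma)$, at a further cost of $\poly(q)$.
\end{proof}

\subsection{Lookups in a Fixed Table}

The last lemma is Lupanov's bound~\cite{Lup56}, applied to a unit vector. We include the short proof.

\restated{Lemma~\ref{lem_table}}{\lemtable}

\begin{proof}
Compute the $i$-th unit vector of length $m$ with $O(m)$ gates. Every output bit is the XOR of a fixed subset of its coordinates. Cut the coordinates into $\lceil m/g\rceil$ groups of size at most $g=\lfloor\log L\rfloor$. For each group, compute the XORs of all its subsets, with at most $2^g\leq L$ gates. Each output bit is now the XOR of one precomputed value from each group. The total size is $O(m+L\lceil m/g\rceil)=O(mL/\log L)$.
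\end{proof}

\end{document}
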